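\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\phi}{\varphi}
\newcommand{\rcal}{\mathcal{R}}
\newcommand{\tcal}{\mathcal{T}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\jcal}{\mathcal{J}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\uAv}{\overline{\operatorname{Av}}\,}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{{\mathbf 1}}
\numberwithin{equation}{section}
\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{mainprop}{{\sc Proposition}}
\newtheorem{maincor}{{\sc Corollary}}
\newtheorem{maindefin}{{\sc Definition}}
\newtheorem{lem}{Lemma}[section]

\title[Quantum ergodic restriction without asymmetry]
{Quantum ergodic restriction theorems without asymmetry: mirrors and Hecke operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a closed manifold with Anosov geodesic flow which is either a surface or real analytic. For every smooth hypersurface $H\subset M$ we determine the limit distribution of the restrictions $\phi_j|_H$ along a density one subsequence of any orthonormal basis of eigenfunctions. The restrictions are quantum ergodic for all bases if and only if $H$ has no subset of positive area fixed by a reflection of a finite cover of $M$. On such a subset, the usual limit is corrected by a matrix element of a Hecke operator. In particular, quantum ergodic restriction holds on all hypersurfaces with almost everywhere nonzero second fundamental form, and it fails for a suitable basis on each closed geodesic of a compact arithmetic surface. For arbitrary ergodic geodesic flows, we replace the asymmetry hypothesis of Toth and Zelditch by the weaker hypothesis that symmetric returns have zero frequency.
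\end{abstract}

\maketitle

This article concerns the quantum ergodic restriction (QER) problem for Dirichlet data. Toth and Zelditch \cite{TZ} proved that eigenfunctions of an ergodic manifold equidistribute along any hypersurface that is microlocally asymmetric. Their hypothesis involves the geodesic flow for all times and has been checked case by case. Whether it is sharp was left open in \cite{Z}. We show that it is not sharp. For Anosov surfaces and real analytic Anosov manifolds we prove a restriction theorem with no hypothesis on the hypersurface, and deduce a geometric condition that is necessary and sufficient for QER.

Throughout, $(M,g)$ is a closed connected smooth Riemannian manifold of dimension $n\ge2$, and its geodesic flow $G^t$ is ergodic for the Liouville probability measure $\mu$ on $S^*M$. Let $\{\phi_j\}$ be an orthonormal basis with $\Delta\phi_j=\lambda_j^2\phi_j$, and let $N(\lambda)=\#\{j:\lambda_j\le\lambda\}$. We ignore the constant eigenfunction and put $h_j=\lambda_j^{-1}$. Let $H\subset M$ be a smooth embedded hypersurface of finite area, not necessarily closed. By a symbol we mean an element of $S^0_{1,0}(T^*H)$ supported over a compact subset of $H$. For a symbol $a$, set
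\begin{equation}\label{rho}
\begin{gathered}
u_j=\phi_j|_H,\qquad \rho_j(a)=\langle Op_{h_j}(a)u_j,u_j\rangle_{L^2(H)},\\
\omega(a)=\frac{2}{\operatorname{vol}(S^*M)}\int_{B^*H}a(y,\eta)\,(1-|\eta|^2)^{-1/2}\,dy\,d\eta .
\end{gathered}
\end{equation}
We regard $\omega$ as a finite measure on the unit coball bundle $B^*H$. The basis has the {\it QER property} on $H$ if there is a set $S$ of indices of density one along which $\rho_j(a)\to\omega(a)$ for every $a$.

Let $\Sigma=S^*_HM\setminus S^*H$ be the set of unit covectors based on $H$ and transverse to it. Let $r_H:\Sigma\to\Sigma$ reverse the normal component. The {\it symmetric return times} of $v\in\Sigma$ form the set
$$\tcal(v)=\{t\in\R:\ G^tv\in\Sigma,\ \ G^tr_Hv=r_HG^tv\}.$$
The asymmetry hypothesis of \cite{TZ} says that $\tcal(v)=\{0\}$ for almost every $v$.

\begin{maindefin}\label{PERS}
The set of persistent symmetry of $H$ is
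$$\rcal=\Big\{v\in\Sigma:\ \limsup_{T\to\infty}\frac{\#(\tcal(v)\cap[-T,T])}{2T}>0\Big\}.$$
It is invariant under $r_H$, and we also view it as a subset of $B^*H$.
\end{maindefin}

Our first result confines any failure of QER to this set.

\begin{maintheo}\label{T1}
Suppose that $G^t$ is ergodic. For every hypersurface $H$, every orthonormal basis of eigenfunctions and every symbol $a$,
\begin{equation}\label{T1eq}
\limsup_{\lambda\to\infty}\frac1{N(\lambda)}\sum_{\lambda_j\le\lambda}|\rho_j(a)-\omega(a)|\le\int_{\rcal}|a|\,d\omega .
\end{equation}
If $\omega(\rcal)=0$, then every such basis has the QER property on $H$.
\end{maintheo}

To state the main result, write $M=\Gamma\backslash X$, where $X$ is the universal cover. A {\it reflection} of $X$ is an isometric involution whose fixed set is a hypersurface.

\begin{maindefin}\label{MIRROR}
A mirror $P\subset M$ is the image of the fixed set $X^\sigma$ of a reflection $\sigma$ for which $\Gamma_\sigma=\Gamma\cap\sigma\Gamma\sigma$ has finite index $d$ in $\Gamma$. Writing $\Gamma\sigma\Gamma=\bigsqcup_{i=1}^d\Gamma\alpha_i$, we define the Hecke operator of $P$ and its matrix elements by
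$$T_Pf(x)=\frac1d\sum_{i=1}^df(\alpha_ix),\qquad \tau_P(j)=\langle T_P\phi_j,\phi_j\rangle .$$
\end{maindefin}

The reflection $\sigma$ acts on the finite cover $M'=\Gamma_\sigma\backslash X$, and $X^\sigma$ covers a component of its fixed set. Hence $P$ is a compact, immersed, totally geodesic hypersurface. Unfolding gives
\begin{equation}\label{unfold}
\langle T_Pf_1,f_2\rangle_{L^2(M)}=d^{-1}\langle\sigma^*f_1,f_2\rangle_{L^2(M')}.
\end{equation}
So $T_P$ is self-adjoint and $-1\le\tau_P(j)\le1$. It also commutes with $\Delta$.

An isometry is determined by its $1$-jet at a point, so the fixed sets of distinct reflections are transverse. Therefore $P$ determines $\sigma$ up to conjugation by $\Gamma$, and distinct mirrors overlap in zero area. In particular the set
$$\mathcal M(H)=\{\text{mirrors }P:\ H\cap P\text{ has positive area}\}$$
is at most countable.

\begin{maintheo}\label{T2}
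Suppose that $G^t$ is Anosov, and that either $n=2$ or $(M,g)$ is real analytic. Let $H$ be any smooth hypersurface.

{\rm (i)} For each orthonormal basis of eigenfunctions there is a set $S$ of density one such that, for every symbol $a$,
\begin{equation}\label{T2eq}
\rho_j(a)=\omega(a)+\sum_{P\in\mathcal M(H)}\tau_P(j)\,\omega(\one_Pa)+o(1),\qquad j\in S,\ j\to\infty.
\end{equation}

{\rm (ii)} The following are equivalent: {\rm (a)} every orthonormal basis of eigenfunctions has the QER property on $H$; {\rm (b)} $\omega(\rcal)=0$; {\rm (c)} $\mathcal M(H)=\emptyset$. Moreover, if $P\in\mathcal M(H)$, then QER fails on $H$ for every orthonormal basis of joint eigenfunctions of $\Delta$ and $T_P$.
\end{maintheo}

The hypersurface need only be $C^\infty$, even when $g$ is analytic. In both theorems the limits along $S$ also hold for polyhomogeneous pseudo-differential operators of order zero on $H$ (Lemma \ref{EXTRACT}).

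\subsection{Examples}
Theorem \ref{T2} applies to all negatively curved surfaces and all negatively curved locally symmetric manifolds. The following consequences are proved in \S\ref{EX}.

\begin{maincor}\label{C1}
Let $M$ be as in Theorem \ref{T2}. Every orthonormal basis of eigenfunctions has the QER property on every hypersurface whose second fundamental form is nonzero almost everywhere. If $M$ contains no compact immersed totally geodesic hypersurface, then the same holds on every hypersurface. This is the case for complex hyperbolic manifolds of complex dimension at least two.
\end{maincor}

\begin{maincor}\label{C2}
On a compact orientable arithmetic hyperbolic surface, every closed geodesic is a mirror. Hence QER holds for all bases on a geodesic arc if and only if the arc is not part of a closed geodesic.
\end{maincor}

\begin{maincor}\label{C3}
Every closed orientable hyperbolic surface contains curves which violate the asymmetry hypothesis of \cite{TZ} but satisfy $\omega(\rcal)=0$.
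\end{maincor}

The constant in \eqref{T1eq} is optimal. By \eqref{T2eq}, equality holds when $a\ge0$, $H$ is fixed by an isometric involution of a hyperbolic surface, and the basis consists of even and odd functions.

\subsection{Outline of the proofs}
Away from tangential directions, $u_j$ is the sum of two waves which cross $H$ from opposite sides. Each wave equidistributes. Their interference is a matrix element of a Fourier integral operator $F$ quantizing $r_H$. Averaging $F$ in time and taking a trace shows that only the frequency of symmetric returns matters. This gives Theorem \ref{T1}.

The main step towards Theorem \ref{T2} is a rigidity statement about the geodesic flow.

\begin{mainprop}\label{RIGID}
Under the hypotheses of Theorem \ref{T2}, the footpoint of almost every $v\in\rcal$ lies on a mirror $P\in\mathcal M(H)$.
\end{mainprop}

A typical geodesic crosses $H$ with finite frequency. So only finitely many geodesics can be its reflection at a fixed positive proportion of the crossings. Persistent symmetry therefore yields an invariant, finite-valued, measurable correspondence on $S^*M$. We propagate it along stable and unstable manifolds. For analytic metrics this spreads the symmetry up to the directions tangent to $H$, and the eikonal equation then forces $g$ to be even across $H$. For surfaces it shows that the correspondence is a finite covering, and marked length spectrum rigidity supplies the isometry.

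On a mirror, finally, one of the two waves is the reflection of the other on $M'$. Their interference is then computed by quantum ergodicity on $M'$.

\subsection{Comparison to earlier results}
Dyatlov and Zworski \cite{DZ} extended the theorem of \cite{TZ} to Schr\"odinger operators, under the same dynamical hypothesis. Their decorrelation lemma \cite[Lemma 3.1]{DZ} tolerates symmetric returns in a bounded time interval; see also \cite{Z}. The splitting into two waves and the time averaging in \S\S\ref{WSECT}--\ref{PF1} are taken from these papers. Theorem \ref{T1} is a quantitative refinement of their argument.

For Cauchy data no condition on $H$ is needed \cite{CTZ}. That theorem gives \eqref{T2eq} for even eigenfunctions on the fixed set of an involution of $M$ itself, as used by Jung and Zelditch \cite{JZ}.

Young \cite{Y} showed that Hecke eigenvalues can obstruct QER. He proved a formula of the shape \eqref{T2eq} for Eisenstein series on rational vertical geodesics of the modular surface, and conjectured one for cusp forms. For even cusp forms on the imaginary axis, Sun and Zhang obtained the limit along a density one subsequence \cite{SZ1}, and along the full sequence under the generalized Lindel\"of hypothesis \cite{SZ2}. These works use Fourier expansions at the cusp. Theorem \ref{T2} proves such a formula for compact manifolds and shows that there is no other obstruction.

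The proof of Proposition \ref{RIGID} adapts several known techniques: Hopf's argument, the upgrading of measurable invariant objects by holonomies \cite{Li,AV}, non-stationary linearization \cite{KL}, and the recovery of the jet of a metric from nearly tangent geodesics \cite{LSU,SU}. Its conclusion resembles Ratner's description of joinings of horocycle flows \cite{Ra}, which we do not use.

We do not know whether Proposition \ref{RIGID} holds for non-analytic Anosov metrics when $n\ge3$. As in \cite{TZ}, nothing is claimed about subsequences of density zero.

\subsection{Organization}
The correspondence is constructed in \S\ref{CORR}. Proposition \ref{RIGID} is proved in \S\ref{ANALYTIC} for analytic metrics and in \S\ref{SURF} for surfaces. Sections \ref{LWL} and \ref{WSECT} contain the microlocal preliminaries. The two theorems are proved in \S\ref{PF1} and \S\ref{PF2}, and the examples are treated in \S\ref{EX}. The Appendix states the facts (A1)--(A5) that we quote from dynamics and geometry.

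\section{Symmetric returns and the reflection correspondence}\label{CORR}

A {\it local conjugacy} is a local diffeomorphism $\kappa:O\to S^*M$, defined on an open set $O\subset S^*M$, which preserves the generator of $G^t$. The germ of $G^{-t}\kappa G^t$ at a given point is then locally constant in $t$, where defined.

The flow is transverse to $\Sigma$. So the solutions of $G^tv\in\Sigma$ lie on countably many smooth branches $t=t_i(v)$, and a flow-invariant null set of $S^*M$ meets $\Sigma$ in a null set. The $H$-reflection maps of \cite{TZ},
\begin{equation}\label{kappai}
\kappa_i(v)=G^{-t_i(v)}r_HG^{t_i(v)}v,
\end{equation}
are local conjugacies. The collection of their germs is preserved by inversion and by conjugation with $G^t$.

\subsection{Finiteness}
For a Borel set $Y\subset S^*M\times S^*M$, put
$$Y_v=\{w:(v,w)\in Y\},\qquad \nu(Y)=\int\#Y_v\,d\mu(v).$$
On the union of the graphs of the $\kappa_i$, this defines a $\sigma$-finite measure invariant under the diagonal flow. Define
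\begin{gather*}
\tcal(v,w)=\{t:G^tv\in\Sigma,\ G^tw=r_HG^tv\},\\
\delta(v,w)=\limsup_{T\to\infty}\frac{\#(\tcal(v,w)\cap[-T,T])}{2T},
\end{gather*}
and let $Y^{(m)}=\{\delta>1/m\}$. These Borel sets lie in that union of graphs. They are invariant under the diagonal flow and under $(v,w)\mapsto(w,v)$, and
\begin{equation}\label{RY}
\rcal=\bigcup_{m\ge1}\{v\in\Sigma:(v,r_Hv)\in Y^{(m)}\}.
\end{equation}

\begin{lem}\label{FINITE}
For each $m$, $\nu(Y^{(m)})<\infty$. In particular $Y^{(m)}_v$ is finite for almost every $v$.
\end{lem}

\begin{proof}
Let $c(v,w)=\#(\tcal(v,w)\cap[0,1))$. A crossing time of $v$ determines $w$. Hence $\sum_wc(v,w)$ is the number of $t\in[0,1)$ with $G^tv\in\Sigma$. In flow coordinates over either sheet of $\Sigma$, $d\mu$ is a constant multiple of $dt\,dy\,d\eta$. Thus $\int c\,d\nu$ is a constant multiple of the area of $H$, and is finite.

Apply Birkhoff's theorem for $\sigma$-finite measures to $c$, using the time one map and its inverse. The upper limit defining $\delta$ is then a limit $\nu$-almost everywhere. Fatou's lemma gives $\int\delta\,d\nu\le\int c\,d\nu<\infty$.
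\end{proof}

\subsection{Common return times}
From here to the end of \S\ref{SURF}, the flow is Anosov and $Y$ denotes one of the sets $Y^{(m)}$. We write $W^s,W^u$ for the strong stable and unstable leaves, and $E^s,E^u$ for their tangent bundles.

\begin{lem}\label{HOPF}
Let $\kappa:O\to S^*M$ be any local conjugacy, and let $E=\{v\in O:(v,\kappa v)\in Y\}$. There is a set $\Omega\subset S^*M$ of full measure with the following property. If $v\in E\cap\Omega$ and $v'\in W^s(v)\cap\Omega$, then there are a compact set $K\subset E$ and times $t_k\to+\infty$ such that:
\begin{itemize}
\item[(a)] $G^{t_k}v\in K$ and $G^{t_k}v'\in K$;
\item[(b)] $\kappa G^{t_k}$ and $G^{t_k}\kappa$ have the same $1$-jet at $v$, and the same germ if $g$ and $\kappa$ are analytic.
\end{itemize}
The same holds for $W^u$, with $t_k\to-\infty$. Furthermore, $D\kappa(v)$ preserves $E^s$ and $E^u$ for all $v\in E\cap\Omega$.
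\end{lem}

\begin{proof}
Choose increasing compact sets $K_l\subset E$ and open sets $O_l\supset E$ with $\mu(O_l\setminus K_l)\to0$. We impose three conditions on $\Omega$, in both time directions. Each removes a null set.

First, the orbit of every point of $\Omega$ visits each $O_l\setminus K_l$ with frequency equal to its measure. This is Birkhoff's theorem for $\mu$.

Second, every $v\in E\cap\Omega$ lies in some $K_l$ for which the set
$$I_l(v)=\{t>0:\ G^tv\in K_l,\ G^t\kappa v=\kappa G^tv\}$$
has positive density. Indeed, in a finite measure preserving system almost every point of a set returns to that set with positive frequency. We apply this to the graph of $\kappa|_{K_l}$ in $(Y,\nu)$, using Lemma \ref{FINITE}.

Third, whenever $G^{-t}\kappa G^t$ and $\kappa$ agree at $v\in\Omega$, they have the same $1$-jet there, and the same germ in the analytic case. Since the germs are locally constant in $t$, only rational $t$ need be considered. For each such $t$ we use that two smooth maps have equal derivatives at almost every point where they agree. Two analytic maps coincide near almost every such point.

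Now let $v,v'$ be as stated, and let $\theta>0$ be the density of $I_l(v)$. Choose $i\ge l$ with $\mu(O_i\setminus K_i)<\theta$. The set $K_l$ is compact in $O_i$, and $d(G^tv,G^tv')\to0$. So $G^tv'\in O_i$ for all large $t\in I_l(v)$. By the first condition, $G^tv'\in K_i$ for arbitrarily large $t\in I_l(v)$. This proves (a) and (b) with $K=K_i$.

For the last assertion take $v'=v$ and $\zeta\in E^s_v$. By (b),
$$DG^{t_k}D\kappa(v)\zeta=D\kappa(G^{t_k}v)DG^{t_k}\zeta\to0,$$
so $D\kappa(v)\zeta\in E^s$. Reversing time gives the statement for $E^u$.
\end{proof}

\section{Rigidity for real analytic metrics}\label{ANALYTIC}

In this section $(M,g)$ is real analytic. We use the same letters for $Y$, $H$, $\Sigma$, $\rcal$ and their lifts to the universal cover, and we let isometries of $X$ act on $S^*X$.

\subsection{A zero-one law}

\begin{lem}\label{ZEROONE}
In Lemma \ref{HOPF}, suppose that $O$ is connected and $\kappa$ is analytic. Then $E$ has zero or full measure in $O$. In the second case $\kappa$ maps local weak stable leaves to local weak stable leaves.
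\end{lem}

\begin{proof}
Let $v\in E\cap\Omega$, and let $v'\in\Omega$ lie in a small stable disc $D\subset O$ through $v$. Take $t_k$ from Lemma \ref{HOPF}. For large $k$ we have $G^{t_k}D\subset O$, because this disc shrinks and meets the compact set $K$. By (b) and analytic continuation along $D$, $G^{t_k}\kappa v'=\kappa G^{t_k}v'$. By (a), the pair $(G^{t_k}v',\kappa G^{t_k}v')$ belongs to $Y$. Since $Y$ is invariant, $v'\in E$.

Thus, outside a null set, $\one_E$ is constant along local stable leaves. The same holds along local unstable leaves and flow lines. By (A2), $\one_E$ is almost everywhere constant on $O$.

If $E$ has full measure, then $D\kappa$ preserves $E^s$ almost everywhere, and so everywhere by continuity. A $C^1$ curve tangent to $E^s$ is contracted by the flow and hence lies in a stable leaf. This gives the last assertion.
\end{proof}

\subsection{Nearly tangent geodesics}

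\begin{lem}\label{DISC}
Let $B\subset X$ be an embedded analytic $(n-1)$-disc. Suppose that $(v,r_Bv)\in Y$ for a set of $v\in S^*_BX$ of positive measure. Then $B$ is fixed pointwise by a reflection $\sigma$ with $[\Gamma:\Gamma_\sigma]<\infty$.
\end{lem}

\begin{proof}
Let $\Sigma^+_B$ be the set of unit covectors on $B$ pointing strictly to one side. We choose the side so that the hypothesis holds on $\Sigma^+_B$. Near each of its points, $G^tv\mapsto G^tr_Bv$ is an analytic local conjugacy. Since $\Sigma_B^+$ is connected, Lemma \ref{ZEROONE} shows that $(v,r_Bv)\in Y$ for almost all $v\in\Sigma^+_B$. It also shows that all these local conjugacies preserve weak stable leaves.

Fix $x\in B$. By (A3), the local weak stable leaf of $v\in S^*_xX$ is the graph of $db_v$, where $|db_v|=1$ and $b_v(x)=0$. For every $v\in\Sigma_B^+$ based at $x$ we therefore have
\begin{equation}\label{bv}
r_B\,db_v(y)=db_{r_Bv}(y)\qquad\text{for $y\in B$ near $x$}.
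\end{equation}
In Fermi coordinates $(y,s)$ along $B$, the co-metric is $\xi_n^2+q_s(y,\eta)$. We claim that $q_s-q_{-s}$ vanishes to infinite order at $s=0$. Suppose inductively that
$$q_s-q_{-s}=s^kQ(y,\eta)+O(s^{k+1})$$
along $B$, where $Q$ is quadratic in $\eta$. This holds for $k=1$.

Let $v=(\eta,\xi_n)$ with $\xi_n>0$. Put
$$b=b_v,\qquad \tilde b(y,s)=b_{r_Bv}(y,-s),\qquad f=b-\tilde b.$$
By \eqref{bv}, $b$ and $\tilde b$ have the same Cauchy data on $s=0$ near $x$. They solve the eikonal equations for $q_s$ and $q_{-s}$ respectively. Subtracting the equations gives
\begin{equation}\label{eik}
(\partial_sb+\partial_s\tilde b)\,\partial_sf+q_s(d_yb+d_y\tilde b,d_yf)=-s^kQ(y,d_y\tilde b)+O(s^{k+1}),
\end{equation}
where $q_s(\cdot,\cdot)$ is the associated bilinear form.

If $f=O(s^l)$ near $x$ with $1\le l\le k$, then the coefficient of $s^{l-1}$ in \eqref{eik} shows that $f=O(s^{l+1})$, since $\partial_sb\ne0$. Hence $f=O(s^{k+1})$. The coefficient of $s^k$ at $x$ now gives
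$$Q(x,\eta)=-\frac{2\xi_n}{k!}\,\partial_s^{k+1}f(x).$$
By (A3), $\partial_s^{k+1}f(x)$ is bounded independently of $v$. Thus $|Q(x,\eta)|\le C(1-|\eta|^2)^{1/2}$ for $|\eta|<1$. Letting $|\eta|\to1$ gives $Q(x,\cdot)=0$. As $x$ was arbitrary, the claim follows.

By analyticity, $(y,s)\mapsto(y,-s)$ is an isometry near $B$. By (A4) it extends to an isometry $\sigma$ of $X$, which is a reflection fixing $B$.

Since $\sigma G^tv=G^tr_Bv$ on $\Sigma_B^+$, the set $\{v\in S^*X:(v,\sigma v)\in Y\}$ has positive measure. By Lemma \ref{ZEROONE} and the connectedness of $S^*X$, it has full measure. So for almost every $v$, the finite set $Y_{\Gamma v}\subset S^*M$ contains $\Gamma\sigma\gamma v$ for all $\gamma\in\Gamma$. Distinct isometries agree only on a null set. Hence distinct cosets $\Gamma\sigma\gamma$ give distinct points for almost every $v$. It follows that $\Gamma\backslash\Gamma\sigma\Gamma$ is finite, and its cardinality is $[\Gamma:\Gamma_\sigma]$.
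\end{proof}

\subsection{Proof of Proposition \ref{RIGID} in the analytic case}
Suppose that the conclusion fails. By \eqref{RY}, for some $Y$ there is a set $\rcal'\subset\Sigma$ of positive measure on which $(v,r_Hv)\in Y$, and whose footpoints avoid all mirrors in $\mathcal M(H)$. After removing a null set, we may assume that every nonempty fiber of $\rcal'\to H$ has positive measure. We work in $X$.

Each $v\in\rcal'$ has a symmetric return time $t\ne0$. Let $x$ and $y$ be the footpoints of $v$ and $G^tv$. Then $y\in H$, and the footpoint of $G^tr_Hv$ is $\gamma y$ for some $\gamma\in\Gamma$. Since $\exp_x$ is a diffeomorphism, $\gamma\ne1$ and
\begin{equation}\label{bis}
d(x,y)=d(x,\gamma y).
\end{equation}
There are countably many $\gamma$ and countably many smooth branches of $t$. So one choice of both serves a subset of $\rcal'$ of positive measure. On such a branch, $v\mapsto(x,y)$ is a local diffeomorphism into $H\times H$. Indeed, its inverse takes $(x,y)$ to the direction at $x$ of the geodesic joining them.

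By Fubini's theorem we can now fix $y$ so that \eqref{bis} holds on a set $A$ of footpoints of $\rcal'$ of positive area. The function $d(\cdot,y)-d(\cdot,\gamma y)$ is analytic near its zero set. Its gradient does not vanish there, because two distinct points at the same distance from $x$ lie in distinct directions. Shrinking $A$, we may therefore assume that it lies in an analytic disc $B$.

At almost every $x\in A$ we have $T_xH=T_xB$, and so $r_H=r_B$. Since the fibers of $\rcal'$ over $A$ have positive measure, Lemma \ref{DISC} applies to $B$. Thus $A$ projects into a mirror, which then belongs to $\mathcal M(H)$. This is a contradiction. \qed

\section{Rigidity for surfaces}\label{SURF}

In this section $n=2$ and $g$ is smooth, so $E^s$ and $E^u$ are line bundles.

\subsection{Holonomies}
For nearby $v,v'$, let $I_{v,v'}:T_vS^*M\to T_{v'}S^*M$ be the map close to the identity which preserves the three lines of the Anosov splitting and is isometric on each. For $v'\in W^s(v)$ define
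$$\Pi_{v,v'}=\lim_{t\to\infty}DG^{-t}\circ I_{G^tv,G^tv'}\circ DG^t .$$
On each line this is an infinite product of ratios of expansion rates. The rates are H\"older continuous and $d(G^tv,G^tv')$ decays exponentially. So the product converges uniformly for pairs at bounded leaf distance. Thus $\Pi$ is continuous on such pairs and equivariant under the flow, and $\Pi_{v',v''}\Pi_{v,v'}=\Pi_{v,v''}$.

On $W^s(v)$, integrate from $v$ the $E^s_v$-valued one-form $z\mapsto\Pi_{z,v}|_{E^s}$. This gives a diffeomorphism of $W^s(v)$ onto an interval of $E^s_v$. The interval contains a neighborhood of $0$ of uniform size, so by equivariance it is all of $E^s_v$. The inverse $\ell_v:E^s_v\to W^s(v)$ depends continuously on $v$ in $C^1_{loc}$, and
\begin{equation}\label{ell}
\begin{gathered}
D\ell_v(0)=\mathrm{Id},\qquad G^t\ell_v=\ell_{G^tv}DG^t,\\
\ell_{v'}^{-1}z=\Pi_{v,v'}(\ell_v^{-1}z-\ell_v^{-1}v').
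\end{gathered}
\end{equation}

Let $\jcal$ be the space of triples $(v,w,L)$, where $L:T_vS^*M\to T_wS^*M$ is an isomorphism preserving $E^s$, $E^u$ and the generator. The map $(v,w,L)\mapsto v$ makes $\jcal$ a continuous bundle over $S^*M$, and the flow acts on it. For $v'\in W^s(v)$ define $h^s_{v,v'}:\jcal_v\to\jcal_{v'}$ by
\begin{equation}\label{hol}
h^s_{v,v'}(w,L)=(w',\,\Pi_{w,w'}L\,\Pi_{v,v'}^{-1}),\qquad w'=\ell_wL\ell_v^{-1}v'.
\end{equation}
By the last identity in \eqref{ell}, this is a bijection with inverse $h^s_{v',v}$. It is jointly continuous for $v'$ in the local leaf of $v$. Reversing time defines $h^u$.

Let $\hat Y$ be the set of $1$-jets $(v,\kappa_iv,D\kappa_i(v))$ of the maps \eqref{kappai} for which $(v,\kappa_iv)\in Y$. It is invariant under the flow and under inversion of jets. For $v$ in an invariant set $\Omega_0$ of full measure, the fiber $\hat Y_v$ is finite, projects bijectively to $Y_v$, and lies in $\jcal_v$. This follows from Lemmas \ref{FINITE} and \ref{HOPF}, and from the equality of $D\kappa_i$ and $D\kappa_l$ almost everywhere on $\{\kappa_i=\kappa_l\}$.

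\begin{lem}\label{INV}
There is a flow-invariant set $\Omega_1$ of full measure such that $h^s_{v,v'}\hat Y_v=\hat Y_{v'}$ whenever $v,v'\in\Omega_1$ lie on the same stable leaf. The same holds for $h^u$.
\end{lem}

\begin{proof}
Let $\Omega'$ be the intersection of $\Omega_0$ with the sets given by Lemma \ref{HOPF} for all the $\kappa_i$. Take $v,v'\in\Omega'$ on one stable leaf. Let $(w,L)\in\hat Y_v$ be the jet of $\kappa=\kappa_i$, and let $w'$ be as in \eqref{hol}. With $K$ and $t_k$ from Lemma \ref{HOPF}, put
\begin{gather*}
v_k=G^{t_k}v,\qquad w_k=G^{t_k}w=\kappa v_k,\qquad \zeta=\ell_v^{-1}v',\\
\zeta_k=DG^{t_k}\zeta,\qquad \beta_k=DG^{t_k}L\zeta=D\kappa(v_k)\zeta_k .
\end{gather*}
Since $v_k\in K$, we have $|\beta_k|\asymp|\zeta_k|\to0$. The two points
$$\kappa G^{t_k}v'=\kappa\,\ell_{v_k}\zeta_k,\qquad G^{t_k}w'=\ell_{w_k}\beta_k$$
agree to first order in $\zeta_k$, uniformly over $K$. Their distance is therefore $o(|\beta_k|)$. By uniform transversality, the local weak unstable leaf of the first point meets the local stable leaf of $w_k$ at a point $\ell_{w_k}((1+o(1))\beta_k)$, after a distance $o(1)$.

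Apply $G^{-t_k}$. The intersection point goes to $\ell_w((1+o(1))L\zeta)$, which tends to $w'$. Distances along weak unstable leaves grow by at most a bounded factor. Hence
$$G^{-t_k}\kappa G^{t_k}v'\to w'.$$
These points lie in the finite set $Y_{v'}$, because $G^{t_k}v'\in K\subset E$. So they equal $w'$ for large $k$.

The corresponding element of $\hat Y_{v'}$ is $(w',L')$, where
$$L'=DG^{-t_k}D\kappa(G^{t_k}v')DG^{t_k},\qquad\text{while}\qquad L=DG^{-t_k}D\kappa(v_k)DG^{t_k}.$$
Both derivatives of $\kappa$ preserve the splitting. By uniform continuity, on each of the three lines
$$D\kappa(G^{t_k}v')=(1+o(1))\,I_{w_k,G^{t_k}w'}\,D\kappa(v_k)\,I_{v_k,G^{t_k}v'}^{-1}.$$
Letting $k\to\infty$ gives $L'=\Pi_{w,w'}L\Pi_{v,v'}^{-1}$. Thus $h^s_{v,v'}\hat Y_v\subset\hat Y_{v'}$. Equality follows on exchanging $v$ and $v'$. The unstable case is identical.

By equivariance, the conclusion extends to the invariant set $\Omega_1$ of those $v$ with $G^tv\in\Omega'$ for almost every $t$.
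\end{proof}

\subsection{The correspondence is a covering}

\begin{lem}\label{COVER}
Suppose that $\nu(Y)>0$. There is a compact invariant set $Z\subset\jcal$ such that $Z_v=\hat Y_v$ for almost every $v$. Both $p(v,w,L)=v$ and $q(v,w,L)=w$ are finite coverings $Z\to S^*M$.
\end{lem}

\begin{proof}
By absolute continuity, for almost every $v_0\in\Omega_1$, almost every point of $W^s(v_0)$ lies in $\Omega_1$. Each $v$ in a neighborhood of $v_0$ of uniform size is reached by a unique short path
$$v_1\in W^s(v_0),\qquad v_2\in W^u(v_1),\qquad v=G^tv_2,$$
which depends continuously on $v$. The weak unstable foliation is absolutely continuous and $\Omega_1$ is invariant. So $v_1,v_2\in\Omega_1$ for almost every $v$, and Lemma \ref{INV} then gives
$$\hat Y_v=G^t\,h^u_{v_1,v_2}\,h^s_{v_0,v_1}\hat Y_{v_0}.$$
The right side is a union of finitely many disjoint continuous sections of $\jcal$. Such neighborhoods cover $S^*M$. On overlaps the unions agree almost everywhere, hence everywhere. They define a set $Z$ on which $p$ is a finite covering.

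The set $Z$ is the support of the lift of $\nu$ to $\hat Y$. The flow preserves this measure. Inversion of jets preserves its null sets, since the $\kappa_i$ are local diffeomorphisms. Both therefore preserve $Z$. As inversion exchanges $p$ and $q$, the map $q$ is a covering too.
\end{proof}

\begin{lem}\label{ISOM}
Let $Z_0$ be a component of $Z$. There are $c\in\R$ and an isometry $\sigma$ of $X$ commensurating $\Gamma$ such that $(p,q)(Z_0)$ is the projection of $\{(v,G^c\sigma v):v\in S^*X\}$.
\end{lem}

\begin{proof}
Let $\tilde Z$ be the universal cover of $Z_0$, with deck group $\Lambda$. Lift $p,q$ to maps $\tilde p,\tilde q:\tilde Z\to S^*X$. These commute with the flow and are equivariant under homomorphisms $p_*,q_*:\Lambda\to\Gamma$. The images of $p_*,q_*$ have finite index. Their kernels are cyclic, being generated by a power of the circle fiber.

A finite index subgroup of $\Gamma$ has no nontrivial cyclic normal subgroup. Hence the two kernels coincide, and $\theta=q_*p_*^{-1}$ is an isomorphism between finite index subgroups of $\Gamma$.

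We check that $\theta$ preserves lengths of closed geodesics. Let $1\ne\gamma\in p_*\Lambda$ have length $l$, and choose $z\in\tilde Z$ with $\tilde pz$ tangent to its axis. Since $p$ is a finite covering, the orbit of $z$ closes up in $Z_0$. So $G^{kl}z=\alpha z$ for some $k\ge1$ and some $\alpha\in\Lambda$ with $p_*\alpha=\gamma^k$. Then $\theta(\gamma)^k\tilde qz=G^{kl}\tilde qz$. By (A1), $\theta(\gamma)$ has length $l$.

Pass to a finite index subgroup on which both surfaces are orientable. By (A5), $\theta$ is there given by conjugation with an isometry $\sigma$, which thus commensurates $\Gamma$. The maps $\tilde q$ and $\sigma\tilde p$ are equivariant under the same homomorphism of a cocompact group, so they stay a bounded distance apart. By (A1),
$$\tilde qz=G^{c(z)}\sigma\tilde pz$$
for a unique $c(z)$. The function $c$ is continuous and flow-invariant. It descends to a connected finite cover of $S^*M$, so it is constant by ergodicity.
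\end{proof}

\subsection{Proof of Proposition \ref{RIGID} for surfaces}
We lift $H$ to $X$. By \eqref{RY} and Lemmas \ref{COVER} and \ref{ISOM}, $\rcal$ is covered up to a null set by countably many sets
$$A=\{v\in\Sigma:\ r_Hv=G^c\alpha v\},$$
where $c\in\R$ and $\alpha$ is an isometry commensurating $\Gamma$. Here we used that the exceptional null set of $S^*M$ is flow-invariant.

Suppose that $A$ has positive measure. Almost every point of $A$ has a footpoint $x$ whose fiber $A_x$ has positive measure. For such $x$, a positive measure set of geodesics from $\alpha x$ reaches $x$ at time $c$. As $\exp_{\alpha x}$ is injective, $c=0$ and $\alpha x=x$. The linear maps $d\alpha_x$ and $r_H$ then agree on $A_x$, so they are equal. Hence $\alpha$ is a reflection which fixes the footpoints of almost all of $A$. Its mirror belongs to $\mathcal M(H)$. \qed

\section{Local Weyl laws}\label{LWL}

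For a sequence $c_j$, let $\Av c_j$ be the limit of $N(\lambda)^{-1}\sum_{\lambda_j\le\lambda}c_j$ as $\lambda\to\infty$, and let $\uAv c_j$ be the upper limit. We use three standard facts \cite{Ho,Zw}.
\begin{itemize}
\item The pointwise Weyl law: $\Av|\phi_j(x)|^2=1/\operatorname{vol}(M)$, uniformly in $x$.
\item The local Weyl law: if $B\in\Psi^0(M)$ has principal symbol $b$, then $\Av\langle B\phi_j,\phi_j\rangle=\int b\,d\mu$.
\item Quantum ergodicity: $\Av|\langle B\phi_j,\phi_j\rangle-\int b\,d\mu|=0$.
\end{itemize}
By the first, $\Av\|u_j\|^2<\infty$. A change of quantization alters $\rho_j(a)$ by $O(h_j)\|u_j\|^2$, so it does not affect any average.

\begin{lem}\label{TRACE}
Let $F$ be bounded on $L^2(M)$, with essential norm $\|F\|_e$, and suppose that $WF'(F)\subset\{|\xi|=|\xi'|\}$. Let $\ecal=\{v\in S^*M:(v,v)\in WF'(F)\}$. Then
$$\limsup_{\lambda\to\infty}\Big|\frac1{N(\lambda)}\sum_{\lambda_j\le\lambda}\langle F\phi_j,\phi_j\rangle\Big|\le\|F\|_e\,\mu(\ecal)^{1/2}.$$
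\end{lem}

\begin{proof}
We argue as in \cite[\S\S2--3]{DZ}. Take $Q\in\Psi^0(M)$ equal to $I$ microlocally near the compact set $\ecal$, with symbol of squared $L^2$ norm at most $\mu(\ecal)+\epsilon$. Since $Q\phi_j\to0$ weakly,
$$|\langle FQ\phi_j,\phi_j\rangle|\le\|F\|_e\|Q\phi_j\|+o(1).$$
By the local Weyl law, this term contributes at most $\|F\|_e(\mu(\ecal)+\epsilon)^{1/2}$.

Modulo a smoothing operator, $F_1=F(I-Q)$ is a finite sum of terms $Q_1F_1Q_2$, where $Q_1,Q_2\in\Psi^0(M)$ have disjoint microsupports. For $f\in C_c^\infty(0,\infty)$, the operator $f(h\sqrt\Delta)$ is a semi-classical pseudo-differential operator. Hence
$$\operatorname{Tr}\big(f(h\sqrt\Delta)Q_1F_1Q_2\big)=\operatorname{Tr}\big(F_1Q_2f(h\sqrt\Delta)Q_1\big)=O(h^\infty).$$
The matrix elements are bounded. So we may let $f$ approach $\one_{[0,1]}$, and obtain $\Av\langle F_1\phi_j,\phi_j\rangle=0$.
\end{proof}

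The next statement is the Weyl law on $H$; compare \cite{TZ,DZ}.

\begin{lem}\label{WEYLH}
For every symbol $a$, $\Av\rho_j(a)=\omega(a)$.
\end{lem}

\begin{proof}
Let $0\le f\in C_c^\infty(1-\epsilon,1+\epsilon)$, with $\int f(r)\,dr/r=1$. Restrict the kernel of $f(h\sqrt\Delta)$ to $H\times H$. The result is $(2\pi h)^{-1}$ times the kernel of a semi-classical operator on $H$ with principal symbol $\int f(|\xi|)\,d\xi_n$. Therefore
$$(2\pi h)^n\sum_jf(h\lambda_j)\langle Op_h(a)u_j,u_j\rangle\to\int_{T^*_HM}f(|\xi|)\,a(y,\eta)\,dy\,d\eta\,d\xi_n .$$
In this sum $\|Op_h(a)-Op_{h_j}(a)\|=O(\epsilon)+o(1)$. So the mean of $\rho_j(a)$ with weights $f(h\lambda_j)$ is $\omega(a)+O(\epsilon)+o(1)$.

Integrate the weights against $dh/h$ over $h\ge\lambda^{-1}$. The new weights lie in $[0,1]$ and equal $\one_{\lambda_j\le\lambda}$ unless $|\lambda_j/\lambda-1|\le\epsilon$. By the pointwise Weyl law, the latter indices contribute $O(\epsilon)+o(1)$ to the mean. Now let $\epsilon\to0$.
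\end{proof}

Let $m=(m_j)$ be a sequence of measurable functions on $H$ with $0\le m_j\le2$. Define the seminorm
$$D_m(a)=\uAv|\rho_j(a)-\omega(m_ja)|,$$
and write $D$ for $D_m$ when $m_j\equiv1$. Lemma \ref{WEYLH} gives $\Av\|Op_{h_j}(a)u_j\|^2=\omega(|a|^2)$. By the Cauchy--Schwarz inequality, $D_m(a)\le C\|a\|_{L^2(\omega)}$. Hence {\it $D_m$ extends to a continuous seminorm on $L^2(\omega)$}. The extension satisfies
\begin{equation}\label{mm}
|D_m(a)-D_{m'}(a)|\le\sup_j\,\omega(|m_j-m_j'|\,|a|).
\end{equation}
Smooth functions with compact support in $\{|\eta|<1\}$ are dense in $L^2(\omega)$. So the tangential directions need no separate treatment.

\begin{lem}\label{EXTRACT}
If $D_m=0$, then there is a set $S$ of density one along which $\rho_j(a)-\omega(m_ja)\to0$ for all symbols $a$. The same holds if $Op_{h_j}(a)$ is replaced by a compactly supported polyhomogeneous operator of order zero with principal symbol $a$.
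\end{lem}

\begin{proof}
The usual diagonal argument \cite[Theorem 15.5]{Zw} gives such a set for any countable family of symbols. Take cutoffs $\zeta_k\in C_c^\infty(H)$ exhausting $H$, and a compactly supported cutoff $\chi=\chi(|\eta|)$ equal to one near $B^*H$. Let the family consist of $\zeta_k^2$, $\zeta_k^2(1-\chi)^2$ and a countable dense subset of $C_c^\infty(T^*H)$.

Along $S$, each $\|\zeta_ku_j\|$ is then bounded, and $Op_{h_j}(\zeta_k(1-\chi))u_j\to0$. The bound $\|Op_h(a)\|\le\sup|a|+o(1)$ extends the convergence to all symbols.

For a polyhomogeneous operator, split off the frequencies $|\eta|\lesssim\epsilon$ with the semi-classical cutoff $\chi(|\eta|/\epsilon)$. What remains is a semi-classical operator. Along $S$, the squared norm of the low frequency part of $\zeta_ku_j$ has upper limit at most $2\omega(\chi(|\eta|/\epsilon)^2)$. This tends to zero with $\epsilon$.
\end{proof}

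\section{Decomposition of matrix elements}\label{WSECT}

Let $U(t)=e^{it\sqrt\Delta}$ and $Wf(t,y)=(U(t)f)(y)$ for $(t,y)\in\R\times H$. Fix a point of $\{|\eta|<1\}\subset T^*H$. For $z$ near it, let $\xi_\pm(z)\in\Sigma$ be the two lifts of $z$. Choose small coordinate neighborhoods $V\Subset V'$ of the point, and $\epsilon>0$, such that
$$\iota_\pm(t,z)=G^t\xi_\pm(z)$$
are diffeomorphisms of $(-2\epsilon,2\epsilon)\times V'$ onto disjoint open subsets of $S^*M$. We call such a set $V$ {\it small}. For $\tau>0$, identify the ray through $(t,\tau,y,\eta)\in T^*(\R\times H)$ with $(t,z)$, where $z=(y,\eta/\tau)$.

Away from tangential directions, $W$ is a Fourier integral operator of order zero whose canonical relation is a local canonical graph. It relates the ray $(t,z)$ to the rays $\iota_\pm(t,z)$, with $\tau=|\xi|$; see \cite{TZ} and \cite[\S4]{DZ}. Let $\Theta\in\Psi^0(\R\times H)$ be compactly supported and microsupported in $(-2\epsilon,2\epsilon)\times V'$, with $\Theta=I$ microlocally near $[-\epsilon,\epsilon]\times\overline V$. Then
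$$\Theta W=W_++W_-,$$
where $W_\pm$ has order zero and is associated with the graph of $\iota_\pm^{-1}$. In particular $W_\pm$ is bounded on $L^2$.

Fix a real $\chi\in C_c^\infty(-\epsilon,\epsilon)$ with $\int\chi^2=1$. For $a\in C_c^\infty(V)$, let $A_a\in\Psi^0(\R\times H)$ be the operator $\chi(t)^2a(y,D_y/D_t)$. Here the symbol is cut off smoothly to $\tau\ge1$, and the operator is composed on the right with a compactly supported cutoff equal to one near the support of the symbol in $(t,y)$. With the coordinate quantization on $H$,
$$A_a(e^{i\lambda t}u)=\chi(t)^2e^{i\lambda t}Op_{1/\lambda}(a)u+O(\lambda^{-\infty})\|u\|.$$
Since $W\phi_j=e^{i\lambda_jt}u_j$ and $\|u_j\|$ grows at most polynomially,
\begin{equation}\label{split}
\rho_j(a)=\langle A_a(W_++W_-)\phi_j,(W_++W_-)\phi_j\rangle+o(1).
\end{equation}
This identity holds for any bounded sequence of eigenfunctions with eigenvalues tending to infinity. Put
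$$B_\pm(a)=W_\pm^*A_aW_\pm,\qquad B(a)=B_+(a)+B_-(a),\qquad F_\pm(a)=W_\mp^*A_aW_\pm .$$

\begin{lem}\label{DIAG}
The principal symbol of $B(a)\in\Psi^0(M)$ has integral $\omega(a)$, and
\begin{equation}\label{DF}
D(a)\le\uAv\big(|\langle F_+(a)\phi_j,\phi_j\rangle|+|\langle F_-(a)\phi_j,\phi_j\rangle|\big).
\end{equation}
\end{lem}

\begin{proof}
The operators $B_\pm(a)$ are pseudo-differential by Egorov's theorem. The wave front relations of $F_\pm(a)$ miss the diagonal, so their matrix elements have mean zero by Lemma \ref{TRACE}. Averaging \eqref{split} and using Lemma \ref{WEYLH} identifies the integral. Quantum ergodicity for $B(a)$ then gives \eqref{DF}.
\end{proof}

\begin{lem}\label{LONE}
For all $a\in L^2(\omega)$, $D(a)\le\omega(|a|)$.
\end{lem}

\begin{proof}
By density and a partition of unity, we may assume that $a\in C_c^\infty(V)$ with $V$ small. Let $\zeta\in C_c^\infty(V)$ be real and equal to one on $\supp a$. For $e>0$ put
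$$a_1=a(|a|^2+e)^{-1/4},\qquad a_2=\zeta(|a|^2+e)^{1/4}.$$
Let $C_i\in\Psi^0(\R\times H)$ be compactly supported with symbol $\chi a_i$. Modulo compact operators, $A_a=C_2^*C_1$ and $C_i^*C_i=A_{|a_i|^2}$. Hence
\begin{align*}
\sum_\pm|\langle F_\pm(a)\phi_j,\phi_j\rangle|
&\le\sum_\pm\|C_1W_\pm\phi_j\|\,\|C_2W_\mp\phi_j\|+o(1)\\
&\le\tfrac12\langle B(|a_1|^2+|a_2|^2)\phi_j,\phi_j\rangle+o(1).
\end{align*}
By Lemma \ref{DIAG}, $D(a)\le\frac12\omega(|a_1|^2+|a_2|^2)$. Let $e\to0$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{PF1}

\subsection{Time averages of the Fourier integral part}

\begin{lem}\label{FREQ}
Let $V$ be small. There is a constant $C$ such that for all $a\in C_c^\infty(V)$,
$$D(a)\le C\,\sup|a|\;\omega(\rcal\cap\supp a)^{1/4}.$$
\end{lem}

\begin{proof}
By \eqref{DF} and symmetry, it suffices to treat $F=F_+(a)$. We have $\|F\|_e\le C\|A_a\|_e\le C'\sup|a|$. The wave front relation of $F$ lies in the graph of $\kappa=\iota_-\iota_+^{-1}$ over $K=\iota_+([-\epsilon,\epsilon]\times\supp a)$. Put
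$$F_t=U(t)FU(-t),\qquad \ecal_t=\{v\in K:\ G^tv\in K,\ \kappa G^tv=G^t\kappa v\}.$$
The diagonal part of $WF'(F^*F_t)$ lies over $\ecal_t$. Since $\phi_j$ is an eigenfunction,
$$|\langle F\phi_j,\phi_j\rangle|^2\le\Big\|\frac1T\int_0^TF_t\phi_j\,dt\Big\|^2=\frac1T\int_{-T}^T\Big(1-\frac{|t|}T\Big)\langle F^*F_t\phi_j,\phi_j\rangle\,dt.$$
Lemma \ref{TRACE}, Fatou's lemma and the Cauchy--Schwarz inequality give
\begin{equation}\label{var}
\uAv|\langle F\phi_j,\phi_j\rangle|^2\le2\|F\|_e^2\Big(\frac1{2T}\int_{-T}^T\mu(\ecal_t)\,dt\Big)^{1/2}.
\end{equation}

Let $v=\iota_+(s,z)\in\ecal_t$, and write $G^tv=\iota_+(s',z')$. Then $G^{t+s-s'}\xi_\pm(z)=\xi_\pm(z')$ for both signs. So $t$ lies within $2\epsilon$ of $\tcal(\xi_+(z))$. If $z\notin\rcal$, the set $\{t:v\in\ecal_t\}$ therefore has density zero. By Fubini's theorem and bounded convergence,
$$\limsup_{T\to\infty}\frac1{2T}\int_{-T}^T\mu(\ecal_t)\,dt\le\mu\{\iota_+(s,z)\in K:z\in\rcal\}\le C\,\omega(\rcal\cap\supp a).$$
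Inserting this in \eqref{var} proves the lemma.
\end{proof}

\subsection{Completion of the proof}
Let $V$ be small and let $K\subset V\setminus\rcal$ be compact. Choose $a_k\in C_c^\infty(V)$ with $\one_K\le a_k\le1$ and with supports decreasing to $K$. Then $\omega(\rcal\cap\supp a_k)\to0$. By Lemma \ref{FREQ} and continuity, $D(\one_K)=0$.

These indicator functions span a dense subspace of the functions in $L^2(\omega)$ that vanish on $\rcal$. So $D$ is zero on all such functions. By Lemma \ref{LONE},
\begin{equation}\label{DR}
D(a)=D(\one_\rcal a)\le\omega(\one_\rcal|a|),\qquad a\in L^2(\omega).
\end{equation}
This contains \eqref{T1eq}. The last assertion of Theorem \ref{T1} follows from Lemma \ref{EXTRACT}. \qed

\section{Restriction to mirrors: Proof of Theorem \ref{T2}}\label{PF2}

Let $P$ be a mirror, with $\sigma$, $d$ and $M'$ as in the introduction. The geodesic flow of $M'$ is Anosov, and hence ergodic. Write $D_P$ for $D_m$ when $m_j$ is the constant $1+\tau_P(j)$.

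\subsection{Hypersurfaces contained in a mirror}

\begin{lem}\label{INMIRROR}
If $H$ is the image of a disc in $X^\sigma$ that embeds in $M$, then $D_P=0$.
\end{lem}

\begin{proof}
It suffices to consider $a\in C_c^\infty(V)$ with $V$ small. Lift $H$ to the fixed set of $\sigma$ in $M'$, and carry out the construction of \S\ref{WSECT} on $M'$. Then $W\sigma^*=W$ and $\sigma\iota_+=\iota_-$. Comparing wave front relations gives $W_-=W_+\sigma^*$ modulo a smoothing operator.

Consequently $B_-(a)=\sigma^*B_+(a)\sigma^*$ modulo a smoothing operator, and the two symbols have the same integral. As $\operatorname{vol}(M')=d\operatorname{vol}(M)$, Lemma \ref{DIAG} shows that this integral is $\beta=\omega(a)/(2d)$.

Lift $\phi_j$ to $M'$, and put $\psi_j=\phi_j+\sigma^*\phi_j$. By \eqref{split} and \eqref{unfold},
\begin{equation}\label{psi}
\rho_j(a)=\langle B_+(a)\psi_j,\psi_j\rangle+o(1),\qquad\|\psi_j\|^2=2d\,(1+\tau_P(j)).
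\end{equation}
Let $R_T=T^{-1}\int_0^TU(t)(B_+(a)-\beta)U(-t)\,dt$, with principal symbol $r_T$. Since $\psi_j$ is an eigenfunction,
$$|\langle(B_+(a)-\beta)\psi_j,\psi_j\rangle|\le2\sqrt d\,\big(\|R_T\phi_j\|+\|R_T\sigma^*\phi_j\|\big).$$
Each of the systems $\{d^{-1/2}\phi_j\}$ and $\{d^{-1/2}\sigma^*\phi_j\}$ extends to an orthonormal eigenbasis of $M'$. By Weyl's law, it has density $1/d$ in that basis. The local Weyl law on $M'$ therefore bounds both $\uAv\|R_T\phi_j\|^2$ and $\uAv\|R_T\sigma^*\phi_j\|^2$ by $d^2\|r_T\|^2_{L^2}$. This tends to zero as $T\to\infty$, by the mean ergodic theorem.

Hence $\uAv\big|\rho_j(a)-\beta\|\psi_j\|^2\big|=0$. By \eqref{psi}, this says that $D_P(a)=0$.
\end{proof}

\subsection{General hypersurfaces}
The set $H\cap P$ can have positive area and empty interior in $H$, so one more step is needed.

\begin{lem}\label{ONMIRROR}
For any $H$ and any $a\in L^2(\omega)$, $D_P(\one_Pa)=0$.
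\end{lem}

\begin{proof}
Two hypersurfaces are tangent at almost every point of their intersection. So, up to a null set, $H\cap P$ is a countable union of compact sets $K$ of the following kind. The set $K$ lies in a disc $H_0$ as in Lemma \ref{INMIRROR}, and near $K$ the hypersurface $H$ is a graph over $H_0$, tangent to $H_0$ along $K$. Compact subsets of $K$ are of the same kind. It therefore suffices to show that $D_P(\one_Ka)=0$ for symbols $a$ supported near $K$.

Use the graph map to give $H$ and $H_0$ the same coordinates and the same quantization. Take smooth cutoffs $\one_K\le\zeta_k\le1$ with supports decreasing to $K$. Up to $O(h_j)\|u_j\|^2$,
$$\rho_j(\zeta_k^2a)=\langle Op_{h_j}(a)\zeta_ku_j,\zeta_ku_j\rangle.$$
By the pointwise Weyl law, $\Av\|(\zeta_k-\one_K)u_j\|^2\to0$ as $k\to\infty$. Thus
$$\lim_{k\to\infty}\uAv\big|\rho_j(\zeta_k^2a)-\langle Op_{h_j}(a)\one_Ku_j,\one_Ku_j\rangle\big|=0,$$
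and consequently
$$D_P(\one_Ka)=\uAv\big|\langle Op_{h_j}(a)\one_Ku_j,\one_Ku_j\rangle-(1+\tau_P(j))\,\omega(\one_Ka)\big|.$$
The same formula holds for $H_0$. Over $K$, the restrictions of $\phi_j$ and the induced metrics of the two hypersurfaces agree. So the two right sides are equal, and the one for $H_0$ vanishes by Lemma \ref{INMIRROR}.
\end{proof}

\subsection{Proof of (i)}
Put $m_j=1+\sum_{P\in\mathcal M(H)}\tau_P(j)\one_P$. Distinct mirrors overlap in zero area, so $0\le m_j\le2$ almost everywhere.

If $a\in L^2(\omega)$ vanishes outside one mirror $P\in\mathcal M(H)$, then $D_m(a)=D_P(a)=0$ by \eqref{mm} and Lemma \ref{ONMIRROR}. If $a$ vanishes over all these mirrors, then $D_m(a)=D(a)$ by \eqref{mm}. This is zero by \eqref{DR} and Proposition \ref{RIGID}. Such functions span a dense subspace of $L^2(\omega)$, so $D_m=0$. Lemma \ref{EXTRACT} now gives \eqref{T2eq}.

\subsection{Proof of (ii)}
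Proposition \ref{RIGID} shows that (c) implies (b), and Theorem \ref{T1} shows that (b) implies (a). Joint eigenbases of $\Delta$ and $T_P$ exist, so it remains to prove the final assertion.

Let $P\in\mathcal M(H)$ and suppose that $T_P\phi_j=\tau_P(j)\phi_j$. We have
$$T_P^2f(x)=d^{-2}\sum_{i,k}f(\alpha_i\alpha_kx).$$
The double coset $\Gamma\sigma\Gamma$ is closed under inversion. So for each $k$ there is exactly one $i$ with $\alpha_i\alpha_k\in\Gamma$. These terms sum to $d^{-1}f$.

For an isometry $\alpha\notin\Gamma$, the set $\{v:\alpha v\in\Gamma v\}$ is null. Hence Lemma \ref{TRACE} applies to $T_P^2-d^{-1}I$ with $\mu(\ecal)=0$, and
$$\Av\tau_P(j)^2=1/d.$$
Since $|\tau_P(j)|\le1$, we have $|\tau_P(j)|\ge(2d)^{-1/2}$ on a set of indices of lower density at least $1/(2d)$.

Put $c=(2d)^{-1/2}\omega(\one_P)>0$, and choose $f\in C_c^\infty(H)$ with $\omega(|f-\one_P|)<c/2$. By \eqref{T2eq}, for those of these indices that lie in $S$,
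$$|\rho_j(f)-\omega(f)|\ge c/2+o(1).$$
So QER fails, already for a multiplication operator. \qed

\section{Examples: Proofs of the Corollaries}\label{EX}

\subsection{Curved hypersurfaces: Proof of Corollary \ref{C1}}
Write $H$ locally as the graph of a smooth function over a sheet of a mirror $P$. The first and second derivatives of this function vanish almost everywhere on its zero set. As $P$ is totally geodesic, the second fundamental form of $H$ vanishes almost everywhere on $H\cap P$. Under either hypothesis of the corollary we thus have $\mathcal M(H)=\emptyset$, and Theorem \ref{T2} applies. Complex hyperbolic space of complex dimension at least two is analytic, negatively curved, and has no totally geodesic real hypersurfaces. \qed

\subsection{Closed geodesics of arithmetic surfaces: Proof of Corollary \ref{C2}}
Identify the isometry group of the hyperbolic plane with $PGL(2,\R)$. By definition, $\Gamma$ is commensurable with the image of the norm one group $\mathcal O^1$ of an order in a quaternion algebra $\mathfrak A\subset M_2(\R)$ over a totally real field.

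A closed geodesic lifts to the axis of some hyperbolic $\gamma\in\mathcal O^1$. Let $\sigma=\gamma-\gamma^{-1}\in\mathfrak A^\times$. In a basis that diagonalizes $\gamma$, the matrix $\sigma$ is a multiple of $\operatorname{diag}(1,-1)$. It therefore acts as the reflection in the axis.

Now $\sigma\mathcal O\sigma^{-1}$ is another order of $\mathfrak A$, and the norm one groups of any two orders are commensurable. So $\sigma$ commensurates $\Gamma$, and the closed geodesic is a mirror.

Conversely, every mirror of a surface is a closed geodesic. A geodesic arc that meets it in positive length is contained in it. Theorem \ref{T2}(ii) completes the proof. \qed

\subsection{Symmetric returns of zero frequency: Proof of Corollary \ref{C3}}
Let $\gamma\in\Gamma$ represent a simple closed geodesic of length $l$. Take two perpendiculars to its axis at distance $l/2$. Order them so that their reflections satisfy $\sigma_2\sigma_1=\gamma$. Let $H_1,H_2$ be short arcs of these perpendiculars, centered on the axis. They project to disjoint embedded arcs in $M$, whose union we call $H$.

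A nonempty open set of covectors $v$ on $H_1$ reaches $H_2$ transversally at a time $t$ near $l/2$. For these,
$$G^tr_Hv=\sigma_1G^tv=\gamma^{-1}\sigma_2G^tv=\gamma^{-1}r_HG^tv.$$
In $M$, the time $t$ is thus a symmetric return time. So neither $H$ nor any curve containing it is asymmetric in the sense of \cite{TZ}.

The pair of perpendiculars can be slid along the axis, and $M$ has only countably many closed geodesics. For all but countably many positions, neither arc lies on a closed geodesic. Then $\mathcal M(H)=\emptyset$, and $\omega(\rcal)=0$ by Proposition \ref{RIGID}. The same holds for any smooth curve which contains the two arcs and has nonzero geodesic curvature almost everywhere else. \qed

\section{Appendix}

We state the results from dynamics and geometry used above. In (A1)--(A3), $M=\Gamma\backslash X$ is closed with Anosov geodesic flow.

\medskip\noindent
{\bf (A1)} \cite{Kl,Eb}. There are no conjugate points, so each $\exp_x:T_xX\to X$ is a diffeomorphism. The weak stable bundle is transverse to the fibers of $S^*M\to M$. Two unit speed geodesics of $X$ that stay a bounded distance apart for all times differ by a time shift. Each nontrivial element of $\Gamma$ has a unique axis. If $n=2$, then $M$ has negative Euler characteristic.

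\medskip\noindent
{\bf (A2)} \cite{An,FH}. The Anosov splitting is H\"older continuous. The strong and weak stable and unstable foliations are absolutely continuous. Suppose that a measurable function on an open set is, outside a null set, constant along local stable leaves, local unstable leaves and flow lines. Then it is locally constant almost everywhere. In particular, the flow is ergodic on every connected finite cover of $S^*M$.

\medskip\noindent
{\bf (A3)} By the stable manifold theorem \cite{FH}, the local weak stable leaves are $C^\infty$ and depend continuously on the point in the $C^\infty$ topology. They are Lagrangian in $T^*M$, and by (A1) they are local graphs over $M$. Hence the leaf through $v\in S^*_xM$ is locally the graph of $db_v$, where $b_v$ is smooth, $|db_v|=1$ and $b_v(x)=0$. By compactness, each derivative of $b_v$ at $x$ is bounded uniformly in $v$.

\medskip\noindent
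{\bf (A4)} \cite[Ch.~VI, \S6]{KN}. An isometry between connected open subsets of a complete, simply connected, real analytic Riemannian manifold extends to a global isometry.

\medskip\noindent
{\bf (A5)} Consider two closed orientable surfaces with Anosov geodesic flows. An isomorphism of their fundamental groups that preserves the lengths of closed geodesics is induced by an isometry. This combines the Dehn--Nielsen theorem with marked length spectrum rigidity. The latter is due to Otal \cite{Ot} and Croke \cite{Cr} in negative curvature, and to Guillarmou, Lefeuvre and Paternain \cite{GLP} in general.

\end{document}
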